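\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary*}{Corollary}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ph}{ph}
\def\la{\lambda}\def\e{\varepsilon}\def\ka{\kappa}
\def\cS{\mathcal S}\def\cM{\mathcal M}\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cD{\mathcal D}
\def\DD{\mathbb D}\def\PP{\mathbb P}
\def\av#1{\langle #1\rangle}

\begin{document}
\title[Signs of Fourier coefficients]{The Signs of the Fourier Coefficients\\ of Arbitrary Cusp Forms and Quasimodular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-zero cusp form of integral weight on a congruence subgroup, if its Fourier coefficients are real, has asymptotically as many positive coefficients as negative ones. The form need not be a Hecke eigenform, and it may be replaced by any sum of derivatives of cusp forms. If it is not lacunary, then its first $x$ coefficients change sign $\gg x$ times, and in the sense of logarithmic density exactly half of the non-zero coefficients are followed by one of the opposite sign. We also prove that the positive coefficients of any real quasimodular form of even weight have a natural density, which is the first part of a conjecture of Lee. The second part, a lower bound for this density, fails in higher level and implies Lehmer's conjecture in level one.
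\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Questions about signs of Fourier coefficients arise when one compares the representation numbers of two quadratic forms, expands a power of Euler's product, or tries to prove an inequality between quasimodular forms. A non-zero cusp form with real coefficients has infinitely many coefficients of each sign~\cite{KKP}. For Hecke eigenforms much more is known, because the sign is a multiplicative function. Lau and Wu~\cite{LW} showed that each sign occurs with positive frequency, and Matom\"aki and Radziwi\l\l~\cite{MR} showed that the two frequencies are equal and that there is a positive proportion of sign changes. For a general cusp form, even for the square of the discriminant function, the earlier methods known to us (see for instance~\cite{MM}) give only lower bounds for the number of coefficients of each sign, and for the number of sign changes up to~$x$ only a power of $x$ less than the first.

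Here we remove the assumption that the form is an eigenform. We prove that
\begin{itemize}
\item the two signs are equally frequent for every real cusp form of integral weight on a congruence subgroup, including the lacunary ones, and for every real sum of derivatives of such forms;
\item the positive, negative and vanishing coefficients of every real quasimodular form of even weight have natural densities;
\item in the cuspidal case the signs cancel in almost all short intervals, and the signs at $n$ and $n+h$ are uncorrelated on logarithmic average.
\end{itemize}
The reason is that, although no newform occurring in a given form need be larger than the others on average, at almost every individual index~$n$ one of them is far larger than the rest. Which one this is depends on~$n$, but almost never changes when $n$ is multiplied by a fixed prime. Only information about pairs of newforms is needed to see this, and no joint Sato--Tate law is used.

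Sections~\ref{review} and~\ref{statements} contain the background and the statements. The equidistribution of signs is proved in Sections~\ref{dilation} and~\ref{combinations}. The finer results depend on a bound for the frequency of very small Hecke eigenvalues, given in Section~\ref{small}, and are proved in Sections~\ref{eisenstein} and~\ref{changes}. The last section applies them to a conjecture of Lee~\cite{Lee} on quasimodular forms that are positive on the imaginary axis.

\section{Review of quasimodular forms and newforms}\label{review}

We write $q=e^{2\pi i\tau}$ and $D=q\,d/dq$. The letter $p$ always denotes a prime, and ``density'' means natural density unless we say otherwise. We put $\ph z=z/|z|$ for complex $z\ne0$ and $\ph0=0$.

A {\it quasimodular form} will be a finite sum $F=\sum a(n)q^n$ of holomorphic quasimodular forms of integral, possibly different, weights on some group~$\Gamma_1(N)$. (Forms on $\Gamma(N)$ are included by the substitution $\tau\mapsto N\tau$.) Up to a constant, every such $F$ is a linear combination of derivatives of~$E_2$ and of modular forms of positive weight; see~\cite{KZ}, or \cite[\S12]{NSZ} for an arbitrary non-cocompact lattice. We call $F$ {\it real} if all $a(n)$ are real, and {\it cuspidal} if it is a linear combination of derivatives of cusp forms. A cuspidal $F$ is thus a linear combination of functions $D^j\bigl(g(t\tau)\bigr)$, where $g$ is a newform and $t$ times the level of~$g$ divides~$N$.

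Let $f=\sum\la_f(n)n^{(k-1)/2}q^n$ be a newform of weight $k\ge1$ and character~$\psi$. The function $\la_f$ is multiplicative, and for $p$ not dividing the level we have $|\la_f(p)|\le2$ and $\la_f(p)=\psi(p)\overline{\la_f(p)}$. We call $f$ {\it generic} if $k\ge2$ and $f$ has no complex multiplication. Writing $\av{b(p)}$ for the limit of $\pi(x)^{-1}\sum_{p\le x}b(p)$, we have the following known facts.

\smallskip\noindent{\bf(N1)} Let $Z_f$ be the set of primes with $\la_f(p)=0$. If $f$ is generic, then $Z_f$ has density~0 and $\sum_{p\in Z_f}1/p<\infty$. Otherwise $Z_f$ is, up to finitely many primes, a Chebotarev set of density strictly between 0 and~1. (See~\cite{Se}.)

\smallskip\noindent{\bf(N2)} For every Dirichlet character~$\chi$ we have $\av{\chi(p)\la_f(p)}=0$ and $\av{\chi(p)|\la_f(p)|^2}\in\{0,1\}$. The latter average is 1 if $\chi$ is principal.

\smallskip\noindent{\bf(N3)} If $g$ is not a twist of~$f$, then $\av{(|\la_f(p)|^2-|\la_g(p)|^2)^2}$ is a positive integer.

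\smallskip\noindent{\bf(N4)} The primes with $0<|\la_f(p)|<t$ have a density, which tends to 0 with~$t$.

\smallskip\noindent
Here (N2) and (N3) are prime number theorems for Rankin--Selberg $L$-functions~\cite{JS,Sh}. In (N3) they are applied to the adjoint lifts~\cite{GJ} of $f$ and~$g$, which are distinct by \cite[Theorem~4.1.2]{Ra}. Statement (N4) follows from the Sato--Tate theorem~\cite{BGHT} for generic forms and from Hecke's equidistribution theorem for the other forms of weight $\ge2$. It is trivial in weight~1.

Call a set of primes {\it thick}, with constant $c>0$, if for every $\e>0$ it contains a proportion at least $c-o(1)$ of the primes in $(y,(1+\e)y]$ as $y\to\infty$. Such a set stays thick if we remove a set of density less than~$c$. If $b(p)$ is real, then
\begin{equation}\label{thick}
|b|\le4,\quad \av b=0,\quad \av{b^2}=v>0\quad\Longrightarrow\quad \{p:\pm b(p)\ge v/16\}\ \text{ are thick with constant }v/64 .
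\end{equation}
Indeed, the same averages hold on the intervals $(y,(1+\e)y]$, so the positive and negative parts of~$b$ both have mean at least $v/8-o(1)$ there. In particular (N2) shows that, for every multiple $Q$ of the level of~$f$,
\begin{equation}\label{bothsigns}
\text{the two sets }\ \{p\equiv1\ (\mathrm{mod}\ Q):\ \pm\la_f(p)>0\}\ \text{ are thick.}
\end{equation}

Now let $F\neq0$ be cuspidal. Choose one newform from each twist class occurring in~$F$, and enlarge $N$ so that all the twisting characters involved are defined modulo~$N$. Group the terms $D^j(g(t\tau))$ according to the twist class of~$g$ and the number $\alpha=j+(k-1)/2$. This gives $a=\sum_{i\in I}a_i$, where we omit any $a_i$ that vanishes identically, and multiplicativity shows that
\begin{equation}\label{decomp}
a_i(dm)=c_i(d,m)\,g_i(m),\qquad g_i(m)=m^{\alpha_i}\la_i(m)\qquad\text{whenever }(m,Nd)=1 .
\end{equation}
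Here $\la_i=\la_{f_i}$ for one of the chosen newforms~$f_i$, and $c_i(d,m)$ depends on $m$ only modulo~$N$. For $i\ne j$, either $f_i=f_j$ and $\alpha_i\ne\alpha_j$, or $f_j$ is not a twist of~$f_i$. We let $P_i$ be the set of $p\nmid N$ with $\la_i(p)\ne0$, write $\ka_i>0$ for its density, and put $\ka(F)=\max\ka_i$. Thus $\ka(F)=1$ exactly when a generic newform occurs in~$F$.

\section{The main theorems and some examples}\label{statements}

For a real quasimodular form we put $s(n)=\sgn a(n)$ and let $M(x)$ be the number of positive integers $n\le x$ with $a(n)\ne0$. A good example to keep in mind is
$$\Delta^2=q^2-48q^3+1080q^4-15040q^5+143820q^6-\cdots,$$
which is a multiple of the difference of the two eigenforms of weight~24. These two have coefficients of the same average size, so neither can be treated as an error term. We ask:

\smallskip\noindent{\bf Question 1.} How often is $a(n)$ positive?

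\noindent{\bf Question 2.} How often does $a(n)$ change sign?

\smallskip\noindent The next two theorems deal with the first question.

\begin{theorem}\label{equi}
Let $F\ne0$ be real and cuspidal. Then $M(x)\asymp x(\log x)^{\ka(F)-1}$ and
$$\#\{n\le x:a(n)>0\}\ \sim\ \#\{n\le x:a(n)<0\}\ \sim\ \tfrac12M(x).$$
\end{theorem}

The order of magnitude of $M(x)$ for cusp forms of weight $\ge2$ is due to Serre~\cite{Se}; the new statement is the second one. Restricting the coefficients of~$F$ to an arithmetic progression gives another cuspidal form, so the signs are also equidistributed in every progression on which $a(n)$ is not identically zero. Applying the theorem to $\eta(24\tau)^r$, and to the difference of two theta series in one genus (a cusp form, by Siegel's theorem), we obtain:

\begin{corollary*}
{\rm(a)} For every even $r>0$, asymptotically half of the non-zero coefficients of $\prod_{n\ge1}(1-q^n)^r$ are positive.

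{\rm(b)} Let $Q$ and $Q'$ be positive definite integral quadratic forms in an even number of variables, in the same genus and with different theta series. Then $r_Q(n)>r_{Q'}(n)$ for asymptotically half of the $n$ at which these representation numbers differ.
\end{corollary*}

When Eisenstein series are present the signs need not be balanced, but they still have frequencies.

\begin{theorem}\label{dens}
Let $F$ be a real quasimodular form whose components all have even weight. Then each of the sets $\{n:a(n)>0\}$, $\{n:a(n)<0\}$ and $\{n:a(n)=0\}$ has a density.
\end{theorem}

For the second question, say that a {\it sign change} occurs at~$n$ if $a(n)\ne0$ and the next non-zero coefficient has the opposite sign.

\begin{theorem}\label{chg}
Let $F\ne0$ be real and cuspidal. Then $\delta=\lim M(x)/x$ exists, and:
\begin{itemize}
\item[(a)] $\displaystyle\lim_{H\to\infty}\ \limsup_{x\to\infty}\ \frac1{Hx}\int_0^x\Bigl|\sum_{y\le n\le y+H}s(n)\Bigr|\,dy=0$.
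\item[(b)] For every $h\ge1$ and every periodic function~$w$, $\ \sum_{n\le x}w(n)s(n)s(n+h)/n=o(\log x)$.
\item[(c)] The sign changes have logarithmic density $\delta/2$. If a generic newform occurs in~$F$, then the number of sign changes up to~$x$ is $\gg x$.
\end{itemize}
\end{theorem}

For a single newform, (a) and (b) follow from the theorems of Matom\"aki, Radziwi\l\l\ and Tao recalled in Section~\ref{changes}. Our task will be to make those theorems apply to a sequence that is not multiplicative.

\section{Dilation by primes}\label{dilation}

For a set of primes~$P$, let $\cS(P)$ be the set of squarefree products of primes in~$P$, and let $S_P(x)$ be its counting function. If $P$ has density $\ka>0$, then Wirsing's theorem~\cite{Wi} states that
\begin{equation}\label{wirsing}
S_P(x)\ \sim\ \frac{e^{-\gamma\ka}}{\Gamma(\ka)}\,\frac{x}{\log x}\prod_{p\le x,\ p\in P}\Bigl(1+\frac1p\Bigr),
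\end{equation}
where $\gamma$ is Euler's constant. Hence $S_P(tx)\sim tS_P(x)$ for fixed $t>0$, and deleting a prime $p$ from~$P$ multiplies $S_P(x)$ asymptotically by $p/(p+1)$. It follows that, among the $m\le x$ in $\cS(P)$, the events $p\mid m$ for finitely many $p\in P$ become independent as $x\to\infty$, with probabilities $1/(p+1)$.

The following lemma gives cancellation for functions that are multiplicative only in a weak sense. Its proof uses the dual Tur\'an--Kubilius inequality~\cite{El}, as in the work of Daboussi and K\'atai~\cite{Ka}. The device of comparing multipliers of nearly equal size is used in a similar way by Bergelson and Richter~\cite{BR}.

\begin{lemma}\label{dil}
Let $P$ have positive density and let $P^+,P^-\subset P$ be thick. Let $z(p)$ be numbers of modulus~$1$ with $|z(p)-z(p')|\ge c>0$ for all $p\in P^+$, $p'\in P^-$. Let $u$ be a function on $\cS(P)$ with $|u|\le1$. Suppose that for each fixed $p\in P^+\cup P^-$ we have $u(pm)=z(p)u(m)$ for all but $o(S_P(x))$ of the $m\le x$ in $\cS(P)$ that are prime to~$p$. Then $\sum_{m\le x}u(m)=o(S_P(x))$.
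\end{lemma}

\begin{proof}
Let $\mathbb E_x$ denote the average over the $m\le x$ in $\cS(P)$, and put $\mu(x)=\mathbb E_xu$. The functions $X_p(m)=1_{p\mid m}-\frac1{p+1}$ are asymptotically orthogonal, and $\mathbb E_xX_p^2\to p/(p+1)^2$. For $p\in P^+\cup P^-$, writing the multiples of~$p$ as $pm$ with $p\nmid m$ and using the hypothesis, we get
$$\bigl|\,p\,\mathbb E_x(uX_p)-\bigl(z(p)\mu(x/p)-\mu(x)\bigr)\bigr|\le 2/p+o(1).$$
Since $\sum_p4/p^3<1$, Bessel's inequality gives, for every finite set $\mathcal P\subset P^+\cup P^-$,
\begin{equation}\label{bessel}
\limsup_{x\to\infty}\ \sum_{p\in\mathcal P}\frac1p\,\bigl|z(p)\mu(x/p)-\mu(x)\bigr|^2\le4 .
\end{equation}

Fix $\e>0$ and put $I_k=((1+\e)^k,(1+\e)^{k+1}]$. For large~$k$, the sums of $1/p$ over $P^+\cap I_k$ and over $P^-\cap I_k$ are both $\gg1/k$. We can therefore choose finitely many $k$ for which the smaller of these two sums add up to more than $5/\e^2$. By \eqref{bessel}, for every large~$x$ one of these intervals contains primes $p\in P^+$ and $p'\in P^-$ such that $z(p)\mu(x/p)$ and $z(p')\mu(x/p')$ are both within $\e$ of~$\mu(x)$. As $p$ and $p'$ lie in the same interval, $|\mu(x/p)-\mu(x/p')|\le2\e+o(1)$. Hence $c\,|\mu(x/p)|\le4\e+o(1)$, and $\limsup|\mu(x)|\le\e+4\e/c$. Now let $\e\to0$.
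\end{proof}

\section{Linear combinations of Hecke eigenvalues}\label{combinations}

For $d\ge1$ and $b$ prime to~$N$, let $\cM(d,b)$ be the set of squarefree $m\equiv b\pmod N$ prime to~$d$. On this set the coefficients in \eqref{decomp} are constant, so we are led to the following statement.

\begin{proposition}\label{lead}
Let $J$ be a non-empty subset of~$I$, let $c_j\ne0$ $(j\in J)$ be complex numbers, and put
$$A(m)=\sum_{j\in J}c_jg_j(m),\qquad \ka=\max_{j\in J}\ka_j,\qquad T(x)=x(\log x)^{\ka-1}.$$
\begin{itemize}
\item[(i)] For $i\ne j$ in $J$ and any $K>1$, there are only $o(T(x))$ squarefree $m\le x$ prime to~$N$ with $g_i(m)g_j(m)\ne0$ and $K^{-1}\le|g_i(m)/g_j(m)|\le K$.
\item[(ii)] The sum of $\ph A(m)$ over the $m\le x$ in $\cM(d,b)$ is $o(T(x))$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a set of integers {\it negligible} if its counting function is $o(T(x))$. By (N1) the sets $P_i\cap P_j$ have densities, and $\sum_{p\le x,\,p\in P_i}1/p=\ka_i\log\log x+O(1)$. So \eqref{wirsing} gives $S_{P_i}(x)\asymp x(\log x)^{\ka_i-1}$. If $i\in J$ and $P\subset P_i$ has density less than~$\ka$, then $\cS(P)$ is negligible. This is clear if $\ka_i<\ka$. If $\ka_i=\ka$, it follows by deleting from $P_i$ larger and larger finite subsets of $P_i\smallsetminus P$, a set whose reciprocal sum diverges.

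(i) If $f_i=f_j$, the ratio is a non-zero power of~$m$ and there is nothing to prove. So we may assume that $f_j$ is not a twist of~$f_i$, and also that $P=P_i\cap P_j$ has density~$\ka$. Then $P_i$ and $P_j$ differ from $P$ by sets of density~0. On $\cS(P)$ define the additive function $h(m)=\log|\la_i(m)/\la_j(m)|$, and put $e(p)=|\la_i(p)|^2-|\la_j(p)|^2$. For $p\in P$ the numbers $e(p)$ and $h(p)$ have the same sign, and the bound $|\la|\le2$ gives
\begin{equation}\label{eh}
|e(p)|\le8\,|h(p)| .
\end{equation}
By (N2), (N3) and \eqref{thick}, the two sets $\{\pm e(p)\ge1/16\}$ are thick. Remove the primes outside~$P$, and those at which $|\la_i(p)|$ or $|\la_j(p)|$ is below a small constant. By (N4) we are left with thick sets $P^\pm\subset P$ on which $1/128\le\pm h(p)\le L$, for some constant~$L$.

For $0<|\theta|\le1/L$, Lemma~\ref{dil} applies to $u=e^{i\theta h}$ and shows that $\mathbb E_xe^{i\theta h}\to0$. The Fej\'er kernel
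$$\Phi(y)=\Bigl(\frac{\sin(y/2L)}{y/2L}\Bigr)^2=\int_{-1/L}^{1/L}L\,(1-L|\theta|)\,e^{i\theta y}\,d\theta$$
therefore satisfies $\sup_y\mathbb E_x\Phi(h-y)\to0$, by dominated convergence. So $h(m)$ lies in an interval of given length for only $o(T(x))$ values $m\le x$, uniformly in the position of the interval. Finally, $\log|g_i(m)/g_j(m)|=h(m)+(\alpha_i-\alpha_j)\log m$. The last term varies by a bounded amount for $\e x<m\le x$, and the $m\le\e x$ contribute $O(\e T(x))$ for large~$x$. Letting $\e\to0$ proves~(i).

(ii) Say that $i$ {\it leads} at~$m$ if $|c_ig_i(m)|$ is non-zero and larger than every other $|c_jg_j(m)|$. Put $u_i(m)=\ph(c_ig_i(m))$ if $m\in\cM(d,b)$ and $i$ leads at~$m$, and $u_i(m)=0$ otherwise. By (i), outside a negligible set either all terms of~$A(m)$ vanish or one of them exceeds the others by any prescribed factor. So the sum in (ii) equals $\sum_i\sum_{m\le x}u_i(m)+o(T(x))$.

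Fix~$i$, and let $P$ be $P_i$ with the primes dividing~$d$ removed. Then $u_i$ is supported on $\cS(P)$, so we may assume $\ka_i=\ka$, in which case $S_P(x)\asymp T(x)$. Call $j\in J\smallsetminus\{i\}$ a {\it rival} if $P_i\cap P_j$ has density~$\ka$. Let $P^\pm$ consist of the $p\in P$ with $p\equiv1\pmod N$ and $\pm\la_i(p)>0$ that lie in $P_j$ for every rival~$j$. The last condition removes only a set of density~0, so $P^+$ and $P^-$ are thick by~\eqref{bothsigns}.

Fix $p\in P^\pm$, and let $m\in\cS(P)$ be prime to~$p$. If $j\ne i$ is not a rival, then $g_j(m)=g_j(pm)=0$ outside a negligible set. If $j$ is a rival, then passing from $m$ to~$pm$ multiplies $|c_jg_j/c_ig_i|$ by a fixed positive number. By (i), outside a negligible set this does not affect whether the ratio is less than~1. Also $pm\equiv m\pmod N$. Thus $u_i(pm)=\pm u_i(m)$ outside a negligible set, and Lemma~\ref{dil} completes the proof.
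\end{proof}

\begin{proof}[Proof of Theorem~\ref{equi}]
Put $T(x)=x(\log x)^{\ka(F)-1}$. Let $\cD$ be the set of $d\ge1$ such that every prime factor $p$ of~$d$ satisfies $p\mid N$ or $p^2\mid d$. Then $\sum_{d\in\cD}d^{-2/3}<\infty$, and the sets $d\,\cM(d,b)$ with $d\in\cD$ partition the positive integers. If $m\in\cM(d,b)$ and $a(dm)\ne0$, then $m\in\cS(P_i)$ for some~$i$. Treating $d\le\sqrt x$ and $d>\sqrt x$ separately, we see that the number of $dm\le x$ with $a(dm)\ne0$ and $d>d_0$ is
$$\ll\ T(x)\sum_{d\in\cD,\ d>d_0}\frac1d\ +\ x^{5/6}.$$
Taking $d_0=0$ gives $M(x)\ll T(x)$. Applying Proposition~\ref{lead}(ii) to each of the finitely many pairs $(d,b)$ with $d\le d_0$, and then letting $d_0\to\infty$, gives $\sum_{n\le x}s(n)=o(T(x))$.

It remains to show that $M(x)\gg T(x)$. Choose $i$ with $\ka_i=\ka(F)$ and any $d$ with $a_i(d)\ne0$, so that $c_i(d,1)\ne0$. By Proposition~\ref{lead}(i), we have $a(dm)\ne0$ for all but $o(T(x))$ of the $m\le x$ in $\cM(d,1)\cap\cS(P_i)$. We must show that there are $\gg T(x)$ such~$m$.

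Remove from $P_i$ the primes dividing~$d$, and the primes in those classes modulo~$N$ that contain only finitely many elements of~$P_i$. Call the result~$P$. The classes of the primes in~$P$ generate a subgroup of $(\mathbb Z/N\mathbb Z)^\times$, and each element of this subgroup has a representative in~$\cS(P)$. Fix such representatives, and let $P'$ be $P$ with their prime factors removed. Multiplying each element of $\cS(P')$ by the representative of the inverse of its class gives an injection into $\cM(d,1)\cap\cS(P_i)$ that increases size by a bounded factor. Since $S_{P'}(x)\asymp T(x)$, this finishes the proof.
\end{proof}

\section{Small values of Hecke eigenvalues}\label{small}

For the remaining theorems we need a quantitative form of~(N4). For trivial character it follows from Thorner's effective Sato--Tate theorem~\cite{Th}. Since only an upper bound is required, there is a short proof for all characters that needs no zero-free region.

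\begin{lemma}\label{smallvalues}
If $f$ is generic, then the sum of $1/p$ over the primes $p\ge3$ with $|\la_f(p)|\le(\log\log p)^{-2}$ converges.
\end{lemma}

\begin{proof}
For $p$ not dividing the level, write $\la_f(p)=2\psi(p)^{1/2}\cos\theta_p$ with $0\le\theta_p\le\pi$, and put $U_r(\theta)=\sin((r+1)\theta)/\sin\theta$. Let $\pi_f$ be the unitary automorphic representation attached to~$f$, and let $r\ge2$ be even. By the theorem of Newton and Thorne~\cite{NT}, $\mathrm{Sym}^r\pi_f\otimes\psi^{-r/2}$ is a cuspidal automorphic representation of $\mathrm{GL}_{r+1}$, with the expected local parameters at all places.

Its $L$-function $L_r$ has $p$th coefficient $U_r(\theta_p)$, and all its local roots have modulus at most~1. The logarithm of its conductor is $O(r)$, because symmetric powers do not increase the highest ramification break of a local parameter. Its gamma factor is a product of $r+1$ factors $\Gamma_{\mathbb R}$ with shifts between 0 and~$O(r)$. The completed $L$-function is entire, so by its Hadamard product \cite[Theorem~5.6]{IK} its logarithmic derivative has non-negative real part at every real $\sigma>1$. Hence $-\Re\,(L_r'/L_r)(\sigma)\le O(r\log r)$ for $1<\sigma\le2$. The ramified primes and the higher prime powers contribute $O(r)$, and so
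\begin{equation}\label{symbound}
\sum_pU_r(\theta_p)\,\frac{\log p}{p^\sigma}\ \le\ C_f\,r^2\qquad(1<\sigma\le2).
\end{equation}

Now put $K_R=(U_4+U_8+\dots+U_{4R})^2\ge0$. By the Clebsch--Gordan formula, $K_R=R+\sum c_rU_r$, where $r$ runs over the even integers from 2 to~$8R$ and $0\le c_r\le R^2$. Thus \eqref{symbound} gives
$$\sum_pK_R(\theta_p)\,\frac{\log p}{p^\sigma}\ \le\ \frac R{\sigma-1}+O(R^5).$$
If $|\la_f(p)|\le1/(5R)$, then $\theta_p=\pi/2+\phi$ with $|\phi|\le1/(5R)$. In that case $U_{4j}(\theta_p)=\cos((4j+1)\phi)/\cos\phi\ge\frac12$ for $1\le j\le R$, so $K_R(\theta_p)\ge R^2/4$. Taking $\sigma=1+1/\log y$, we find
$$\sum_{y<p\le y^2,\ |\la_f(p)|\le1/(5R)}\frac1p\ \ll\ \frac1R+\frac{R^3}{\log y}.$$
For $y=\exp(2^k)$ and $R=\lfloor k^2/11\rfloor$, this sum includes all primes of the lemma in $(y,y^2]$ and is $O(k^{-2})$.
\end{proof}

Here is a first consequence. For generic~$f$ and any $\theta>0$,
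\begin{equation}\label{notsmall}
\text{the squarefree $m$ with $0<|\la_f(m)|<m^{-\theta}$ have density }0 .
\end{equation}
Indeed, the integers divisible by a prime $p>y$ as in the lemma have upper density tending to~0 as $y\to\infty$. Almost all other $m\le x$ have at most $2\log\log x$ prime factors. If such an $m$ is squarefree, then $\la_f(m)=0$ or $|\la_f(m)|\gg_y(\log\log x)^{-4\log\log x}$.

\section{Eisenstein series and the existence of densities}\label{eisenstein}

The Eisenstein series of even weight $k\ge2$, together with~$E_2$, are spanned by series whose $n$th coefficient for $n\ge1$ is $\sum_{ee'=n/t}\chi_1(e)\chi_2(e')e^{k-1}$. So for a form as in Theorem~\ref{dens}, the expansion of $a(dm)$ given by \eqref{decomp} acquires finitely many further terms
\begin{equation}\label{eisterms}
c(d,m)\,m^{\alpha}\rho_{r,\chi}(m),\qquad \rho_{r,\chi}(m)=\sum_{e\mid m}\frac{\chi(e)}{e^r},
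\end{equation}
with distinct triples $(\alpha,r,\chi)$. Here $\alpha$ and $r\ge1$ are integers, $\chi$ is a character modulo~$N$, and $c(d,m)$ again depends on $m$ only modulo~$N$. The exponents $\alpha_i$ of the cuspidal terms lie in $\frac12+\mathbb Z$. Restricting the sum in \eqref{eisterms} to those $e$ with no prime factor greater than~$y$ changes it by $O(1/y)$ on average over~$m$.

\begin{lemma}\label{noatom}
Let $G$ be a non-trivial linear combination of functions $\rho_{r,\chi}$ with distinct pairs $(r,\chi)$. Then the upper density of the squarefree $m$ prime to~$N$ with $|G(m)|\le\e$ tends to~$0$ with~$\e$.
\end{lemma}

\begin{proof}
Let $B_p$ $(p\nmid N)$ be independent random variables, equal to 1 with probability $\beta_p=1/(p+1)$ and to 0 otherwise. Let $\gamma_p$ be the vector with coordinates $1+\chi(p)p^{-r}$, indexed by our pairs $(r,\chi)$. The coordinatewise product $W=\prod\gamma_p^{B_p}$ converges almost surely, and its coordinates are non-zero. By the truncation just described, the distribution of $W$ is the limiting distribution of the vector $(\rho_{r,\chi}(m))$. So it suffices to prove that $\PP(\ell(W)=0)=0$ for every linear form $\ell\ne0$.

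We prove this by induction on the number of non-zero coefficients of~$\ell$, allowing any finite set of primes to be omitted from~$W$. The case of one coefficient is clear. Suppose that $\ell$ has at least two, and that the event $E=\{\ell(W)=0\}$ has positive probability. By L\'evy's zero-one law we can fix finitely many $B_p$ so that $E$ has conditional probability greater than~0.9. Omitting these primes and rescaling the coefficients of~$\ell$, we may assume $\PP(E)>0.9$.

Bessel's inequality gives
$$\sum_p\beta_p(1-\beta_p)\bigl(\PP(E\mid B_p=1)-\PP(E\mid B_p=0)\bigr)^2\le1 .$$
Choose two coordinates that occur in~$\ell$. The corresponding coordinates of $\gamma_p$ differ for all $p$ in some reduced residue class, and the reciprocal sum of these primes diverges. So there is a large prime~$p$ in this class for which both conditional probabilities exceed~0.7. If $W'$ is the product with $p$ omitted, then $\ell(W')=\ell(\gamma_pW')=0$ with positive probability. Eliminating one of the two chosen coordinates from these equations gives a non-zero linear form with fewer terms that vanishes at $W'$ with positive probability. This contradicts the induction hypothesis.
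\end{proof}

\begin{proof}[Proof of Theorem~\ref{dens}]
Since $\sum_{d\in\cD}1/d<\infty$, it is enough to treat $a(dm)$ for $m$ in a single set $\cM=\cM(d,b)$. We keep only the terms whose coefficient on this set is non-zero. The terms from non-generic newforms vanish for almost all~$m$ and can be ignored. Let $\beta$ be the largest exponent~$\alpha$ in the terms \eqref{eisterms}, or $-\infty$ if there are none. Let $J$ index the generic terms with $\alpha_j>\beta$, let $A(m)$ be their sum, and put
$$\cA=\{m\in\cM:\ g_j(m)\ne0\ \text{for some}\ j\in J\}.$$
Define $\cA_y$ in the same way, but looking only at the prime factors $p\le y$ of~$m$. This is the intersection of $\cM$ with a periodic set, so it has a density. By (N1) it differs from $\cA$ by a set whose upper density tends to 0 as $y\to\infty$. Hence $\cA$ has a density.

For almost all $m\in\cA$ we have $A(m)\ne0$ and $a(dm)=(1+o(1))A(m)$. Indeed, when $\beta$ is finite, Proposition~\ref{lead}(i) and \eqref{notsmall} give $|A(m)|\ge m^{\beta+1/4}$ for almost all such~$m$, while the other terms are $O(m^{\beta+1/8})$. By Proposition~\ref{lead}(ii), each sign therefore occurs on a subset of~$\cA$ with half the density of~$\cA$.

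If $\beta=-\infty$, then $a(dm)=0$ for almost all $m\in\cM\smallsetminus\cA$, and we are done. Otherwise, for almost all such~$m$ the real number $m^{-\beta}a(dm)$ equals $G(m)+o(1)$, with $G$ as in Lemma~\ref{noatom}. Let $G_y$ be the truncation of $G$ to the primes $p\le y$, which on squarefree integers agrees with a periodic function. By the lemma, $s(dm)=\sgn\Re\,G_y(m)$ on $\cM\smallsetminus\cA_y$, outside a set whose upper density tends to~0 as $y\to\infty$. The level sets of the right-hand side have densities, and the theorem follows.
\end{proof}

\section{Approximation by multiplicative functions and sign changes}\label{changes}

For multiplicative functions of modulus at most~1 we use the usual distance
$$\DD(g,g';x)^2=\sum_{p\le x}\frac{1-\Re\,g(p)\overline{g'(p)}}p .$$
It satisfies the triangle inequality and $\DD(g_1g_2,g_1'g_2';x)\le\DD(g_1,g_1';x)+\DD(g_2,g_2';x)$. Call a family $(g_x)$ of such functions {\it admissible} if, for every Dirichlet character~$\chi$ and every $K>0$,
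$$\inf_{|t|\le Kx}\DD\bigl(g_x,\chi(n)n^{it};x\bigr)\longrightarrow\infty\qquad(x\to\infty).$$
We need two deep results about admissible families. Both are proved in the cited papers in a form that is uniform in the multiplicative functions, so that dependence on~$x$ is allowed.

\smallskip\noindent{\bf(M1)} (Matom\"aki, Radziwi\l\l\ and Tao \cite[Theorem~1.7]{MRT}.) For $H\ge10$ and any real~$\xi$,
$$\limsup_{x\to\infty}\frac1{Hx}\int_0^x\Bigl|\sum_{y\le n\le y+H}g_x(n)e^{2\pi i\xi n}\Bigr|\,dy\ \ll\ \frac{\log\log H}{\log H}.$$

\noindent{\bf(M2)} (Tao \cite[Theorem~1.3]{Ta}, for the linear forms $Qn+b$ and $Qn+b+h$.) Let $Q,b,h\ge1$ and $\e>0$, and let $W$ be large in terms of these. Then for any multiplicative functions $g'_x$ of modulus at most~1,
$$\limsup_{x\to\infty}\ \Bigl|\sum_{x/W<n\le x,\ n\equiv b\ (Q)}\frac{g_x(n)g'_x(n+h)}n\Bigr|\ \le\ \e\log W .$$

\smallskip
To use them, we approximate $s(n)$ by a combination of a {\it bounded} number of multiplicative functions. This is possible because $\log|\la_i(n)/\la_j(n)|$ obeys a central limit theorem. For earlier uses of Erd\H os--Kac type laws for $\log|\la_f(n)|$, see Luca, Radziwi\l\l\ and Shparlinski~\cite{LRS}, and Klurman and Mangerel~\cite{KM}, who compare the coefficients of one eigenform at neighbouring integers.

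\begin{proposition}\label{approx}
Let $F$ be real and cuspidal, and let $\e>0$. There are finitely many periodic functions~$w_\nu$, admissible families $(g_{\nu,x})$ and numbers $t_{\nu,x}$ with $|t_{\nu,x}|\le1$ such that the function
$$s_x(n)=\sum_\nu t_{\nu,x}\,w_\nu(n)\,g_{\nu,x}(n)$$
satisfies $|s_x|\le|I|$ and, for all large~$x$,
$$\sum_{n\le y}|s(n)-s_x(n)|\ \le\ \e y\qquad(\sqrt x\le y\le3x).$$
Moreover $\{n:a(n)\ne0\}$ differs from a periodic set by a set of upper density at most~$\e$.
\end{proposition}

\begin{proof}
It suffices to obtain errors $O(\e)$, with constants depending only on~$F$. Let $\cE$ be the union of the sets of primes in Lemma~\ref{smallvalues} for the generic~$f_i$. Choose $z\ge N+2$ so that $\sum_{p>z}p^{-2}+\sum_{p\in\cE,\,p>z}p^{-1}<\e$. Write $n=dm$, where now $d$ contains the prime factors $p\le z$ and $m$ the others, and choose $d_0$ so that the $n$ with $d>d_0$ have density less than~$\e$. Fixing $d\le d_0$ and the class of $m$ modulo~$N$ divides the remaining integers into finitely many periodic sets, which we call {\it cells}.

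For generic $f_i$ define
$$h_i(n)=\sum_{p\mid n,\ p>z,\ p\notin\cE}\log|\la_i(p)|,\qquad v_i(n)=\prod_{p\mid n,\ p>z,\ p\notin\cE}\ph\la_i(p).$$
By the definition of~$\cE$ we have $h_i(p)=O(\log\log\log x)$ for $p\le3x$. For all but $O(\e y)$ of the $n\le y$, the following hold: $n$ lies in a cell; $m$ is squarefree, exceeds $x^{1/4}$, has at most $2\log\log x$ prime factors and has none in~$\cE$; and $\la_j(m)=0$ for every non-generic~$f_j$. For such~$n$, formula \eqref{decomp} becomes
$$a(n)=\sum_{f_i\ \rm generic}c_i\,m^{\alpha_i}e^{h_i(n)}v_i(n),\qquad h_i(n)=o(\log m),$$
with $c_i$ depending only on the cell. If all the $c_i$ vanish, or if $n$ lies in no cell, we put $s_x(n)=0$. Otherwise let $J$ be the set of $i$ with $c_i\ne0$ for which $\alpha_i$ is largest. The newforms $f_i$ with $i\in J$ are distinct, and each of their terms is larger by a power of~$x$ than any term outside~$J$.

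For $i\ne j$ in $J$, put $h=h_i-h_j$ and
$$\mu(x)=\sum_{p\le x}\frac{h(p)}p,\qquad B(x)^2=\sum_{p\le x}\frac{h(p)^2}p,\qquad Y_{ij}(n)=\frac{h(n)-\mu(x)}{B(x)}.$$
By \eqref{eh} and (N3) we have $B(x)^2\gg\log\log x$, so $\max_{p\le x}|h(p)|=o(B(x))$. The Kubilius--Shapiro theorem \cite[Theorem~12.2]{El} says that under this condition the distribution of $Y_{ij}$ on the integers $n\le x$ tends to the standard normal law. The same holds uniformly on the ranges $n\le y$ with $\sqrt x\le y\le3x$, since there $\mu(y)-\mu(x)=o(B(x))$ and $B(y)\sim B(x)$.

The inequality $|c_i|e^{h_i(n)}>|c_j|e^{h_j(n)}$ has the form $Y_{ij}(n)>y_{ij}$, where $y_{ij}$ depends on $x$ and the cell. Choose $R$ large and $\e'>0$ small, independently of~$x$, so that the conditions
$$|Y_{ij}(n)|\le R-1,\qquad |Y_{ij}(n)-y_{ij}|\ge\e'$$
hold for all cells and all pairs, with at most $\e y$ exceptions $n\le y$. When they hold, one term exceeds all the others by a factor tending to infinity. Hence $a(n)\ne0$, which proves the last assertion of the proposition, and
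\begin{equation}\label{signformula}
s(n)=\sum_{i\in J}\ph(c_i)\,v_i(n)\prod_{j\in J\smallsetminus\{i\}}1_{Y_{ij}(n)>y_{ij}}+o(1).
\end{equation}

Extend the function $1_{Y>y_{ij}}$ on $(-R,R]$ with period~$2R$, and replace it in \eqref{signformula} by a Fej\'er mean of its Fourier series. This mean takes values in $[0,1]$. If its degree is large enough in terms of $R$, $\e$ and~$\e'$, it is within $\e$ of the indicator function at all the points in question, whatever the value of~$y_{ij}$. We define $s_x$ on the cell by the resulting expression. It has the required size and accuracy. When expanded, it is a combination, with coefficients of modulus at most~1, of a fixed number of multiplicative functions
$$g_x(n)=v_i(n)\prod_j\exp\Bigl(\frac{\pi\sqrt{-1}\,k_j\,(h_i(n)-h_j(n))}{R\,B_{ij}(x)}\Bigr),$$
where the integers $k_j$ are bounded and $B_{ij}$ is the function $B$ for the pair~$(i,j)$.

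It remains to check admissibility. The inequality $1-\cos\phi\le\phi^2/2$ and the definition of $B_{ij}$ give $\DD(g_x,v_i;x)=O(1)$, so we need only consider the fixed function~$v_i$. Its values are roots of unity of bounded order, because $(\ph\la_i(p))^2=\psi_i(p)$, where $\psi_i$ is the character of~$f_i$. Let $\ell$ be a common multiple of these orders and the order of~$\chi$. For $1\le|t|\le Kx$, the Vinogradov--Korobov bound for the zeta function gives
$$\ell^2\,\DD(v_i,\chi(n)n^{it};x)^2\ \ge\ \log\log x-\log\bigl|\zeta\bigl(1+\tfrac1{\log x}+i\ell t\bigr)\bigr|-O(1)\ \ge\ \tfrac13\log\log x-O(1).$$
For $|t|\le1$, the function $p^{it}$ varies by less than $\frac12$ on any interval $(y,\frac32y]$. By \eqref{bothsigns}, a fixed positive proportion of the primes in such an interval have $\chi(p)=1$ and $\ph\la_i(p)=1$, and likewise with $\ph\la_i(p)=-1$. For one of these two sets, every prime outside~$\cE$ contributes at least $1/(2p)$ to the square of the distance. Summing over the intervals, we find that this square is again $\gg\log\log x$.
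\end{proof}

\begin{proof}[Proof of Theorem~\ref{chg}]
The last assertion of Proposition~\ref{approx} shows that $\delta$ exists.

(a) Replace $s$ by $s_x$, expand each $w_\nu$ in additive characters, and apply (M1). The upper limit in (a) is then at most $O(\e)+O_\e(\log\log H/\log H)$. Let $H\to\infty$ and then $\e\to0$.

(b) In the sum over $x/W<n\le x$, with $W\ge2$ fixed and $x$ large, replacing both factors $s$ by $s_x$ costs $O(\e\log W)$. Split the new sum into residue classes modulo a common period of $w$ and the~$w_\nu$, and apply (M2) to each of the finitely many terms. If $W$ is large enough in terms of~$\e$, the total is $O(\e\log W)$ for all large~$x$. Adding this estimate at $x$, $x/W$, $x/W^2,\dots$ shows that the sum in (b) is $O(\e\log x)+O_\e(1)$.

(c) Let $w_h(n)$ be 1 if $a(n)$ and $a(n+h)$ are consecutive non-zero coefficients, and 0 otherwise. Then $\sum_hw_h(n)=|s(n)|$, and the indicator function of the sign changes is
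$$\tfrac12\,|s(n)|-\tfrac12\sum_{h\ge1}w_h(n)\,s(n)\,s(n+h).$$
The terms with $h>H$ are supported on a set of upper density at most~$1/H$. By Proposition~\ref{approx}, each $w_h$ agrees with a periodic function outside a set of arbitrarily small upper density. So by (b) each remaining term has logarithmic mean~0, and the sign changes have logarithmic density~$\delta/2$.

Finally, if a generic newform occurs in~$F$, then $\delta>0$ by Theorem~\ref{equi}. Fix $H\ge10$ so that the upper limit in (a) is less than~$\delta/2$. The average over $y\le x$ of $\sum_{y\le n\le y+H}|s(n)|$ tends to~$\delta H$. So for a set of $y\le x$ of measure at least $\delta x/3$, this sum is strictly larger than $|\sum_{y\le n\le y+H}s(n)|$, and $[y,y+H]$ contains a sign change. Hence there are at least $\delta x/(3H)$ sign changes up to $x+H$.
\end{proof}

\section{Application: positive quasimodular forms}\label{positive}

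A quasimodular form is called {\it positive} if $F(it)>0$ for all $t>0$. Such a form is real, but its coefficients need not be positive, as the example of $\Delta$ shows. More generally, Kane, Krishnamoorthy and Lau~\cite{KKL} proved that the prime-indexed coefficients of a combination of derivatives of cusp forms change sign infinitely often. Lee \cite[Conjecture~5.2]{Lee} conjectured that for every positive quasimodular form the set $\{n:a(n)>0\}$ has a density, and that this density is at least~$\frac12$.

\begin{theorem}\label{leethm}
Let $F$ be a positive quasimodular form of weight $k>0$ on $\Gamma_0(N)$.
\begin{itemize}
\item[(a)] The set $\{n:a(n)>0\}$ has a density $\delta^+(F)$.
\item[(b)] If $F$ is cuspidal, then $\delta^+(F)\le\frac12$, with equality if and only if almost all $a(n)$ are non-zero.
\item[(c)] Let $N=1$. If $F$ is not cuspidal, then $\delta^+(F)=1$. If $F$ is cuspidal, then $\delta^+(F)=\frac12$ if and only if at least one of the Hecke eigenforms occurring in~$F$ has $\la_f(n)\ne0$ for all $n\ge1$.
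\end{itemize}
\end{theorem}

\begin{proof}
Since $k$ is even, (a) and (b) follow from Theorems~\ref{dens} and~\ref{equi}. For $N=1$ we have
$$a(n)=\sum_{0\le j<k/2}e_j\,n^j\sigma_{k-1-2j}(n)+O\bigl(n^{k/2-1/4}\bigr),$$
where the $e_j$ all vanish exactly when $F$ is cuspidal. The number $n^j\sigma_{k-1-2j}(n)$ lies between $n^{k-1-j}$ and $n^{k-1-j}(1+\log n)$, and $k-1-j\ge k/2$. So if $F$ is not cuspidal, the first non-zero $e_j$ dominates, and $a(n)$ tends to $+\infty$ or to~$-\infty$. The second case would make $F(it)$ negative for small~$t$.

Now let $F$ be cuspidal. Eigenforms of level one are generic, and no two of them are twists of each other, so \eqref{decomp} has one term for each eigenform in~$F$. If one of them has no vanishing coefficient, its term is non-zero on every set $d\,\cM(d,b)$. Then Proposition~\ref{lead}(i) shows that $a(n)\ne0$ for almost all~$n$.

Otherwise each eigenform $f$ in~$F$ satisfies $\la_f(p^\nu)=U_\nu(\theta_p)=0$ for some prime power~$p^\nu$. This remains true when $\nu+1$ is replaced by any multiple, so we may take the same $\nu$ for all~$f$. The integers exactly divisible by $p^\nu$ for each of these finitely many primes have positive density, and $a(n)=0$ for all of them.
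\end{proof}

Thus the existence statement in Lee's conjecture holds on every $\Gamma_0(N)$. The lower bound does not, and eigenforms already show this. The positive newform $\eta(\tau)^2\eta(11\tau)^2$ has $a(19)=0$, so for it $0<\delta^+<\frac12$, while the positive form $\eta(3\tau)^8$ has complex multiplication and $\delta^+=0$. In level one we do not prove the lower bound, but Theorem~\ref{leethm} identifies what it asks for. It would follow if no eigenform of level one had a vanishing coefficient, and for $F=\Delta$ it is equivalent to Lehmer's conjecture that Ramanujan's function $\tau(n)$ never vanishes.

\end{document}
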